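\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{cord}{Corollary D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\La}{\Lambda}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\wM}{\widetilde M}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Smooth definite $4$-manifolds]
{Smooth definite $4$-manifolds with infinite fundamental groups}
\author{Claude}
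\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Donaldson's diagonalization theorem to equivariant intersection forms. If a closed smooth $4$-manifold has definite $L^2$-cohomology in degree two, then the intersection lattice of its universal covering embeds in a diagonal lattice, provided the fundamental group is residually finite and is geometrically $2$-dimensional, amenable, virtually fibred or virtually RFRS. For geometrically $2$-dimensional groups the reduced intersection form is the identity matrix. As an application, we list these manifolds up to homeomorphism for solvable Baumslag-Solitar groups and for torsion-free virtually polycyclic groups. We also determine the least rank of a form with nontrivial codimension two Arf invariant.
\end{abstract}
\maketitle

\section{Introduction}

We combine gauge theory with approximation by finite coverings to determine the equivariant intersection forms of smooth definite $4$-manifolds. The starting point is the work of Hambleton, Kreck and Teichner \cite{HKT}. They reduce the $s$-cobordism classification of topological $4$-manifolds with a geometrically $2$-dimensional fundamental group $\pi$, under three conditions (W-AA) on the $K$- and $L$-theory of $\pi$, to the classification of hermitian forms on stably free $\Z\pi$-modules. They leave this algebraic problem open \cite[Remark 1.1]{HKT}, even for their main examples, the solvable Baumslag-Solitar groups
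\[
B(k)=\langle a,b\mid aba^{-1}=b^k\rangle,\qquad k\in\Z .
\]
Already for the trivial group there are too many definite forms to list, but by Donaldson's theorem \cite{D} only the diagonal ones occur for smooth manifolds. We will show that the same is true over many group rings.

Unless stated otherwise, $4$-manifolds are closed, connected, and \emph{oriented so that $\sign(M)\ge0$}. We write $\pi=\pi_1(M)$ and $\La=\Z\pi$, and denote by $x\cdot y$ the intersection number of classes $x,y\in\pi_2(M)=H_2(\wM;\Z)$ in the universal covering. The \emph{equivariant intersection form} is
\[
s_M(x,y)=\sum_{g\in\pi}(g^{-1}x\cdot y)\,g\in\La .
\]
Dividing by its radical gives the \emph{reduced form} $s_M^\dag$ on a module $\pi_2(M)^\dag$.

A group is \emph{geometrically $2$-dimensional} if it has a finite aspherical presentation complex $X$. Each $w\in H^2(X;\Z/2)$ is the second Stiefel-Whitney class of an oriented $5$-dimensional thickening of $X$, whose boundary is the \emph{double} $M(X,w)$. This smooth manifold has Euler characteristic $2\chi(X)$, and its equivariant intersection form vanishes \cite[\S3]{HKT}.

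\begin{thma}
Let $M$ be a smooth $4$-manifold with $\chi(M)=\sign(M)=r$, whose fundamental group is a solvable Baumslag-Solitar group or is torsion-free and virtually polycyclic. Then $M$ is homeomorphic to $M_0\,\#\,r\,\CP^2$, where $M_0$ is a double if $\pi\cong B(k)$, and an infra-solvmanifold otherwise. For $\pi\cong B(k)$ and $r>0$ one can take $M_0=M(X,0)$.
\end{thma}

For $k\ne1$, the condition $\chi(M)=\sign(M)$ says that the ordinary intersection form is definite. In general it says that $b^-(M)=b_1(M)-1$. Thus a smooth $4$-manifold with $\pi=\Z^2$ and $b^-=1$ is homeomorphic to an $S^2$-bundle over $T^2$ or to $(T^2\times S^2)\,\#\,r\,\CP^2$. One with $\pi=\Z^4$ and $b^-=3$ is homeomorphic to $T^4\,\#\,r\,\CP^2$.

The next result shows that neither smoothness nor definiteness can be omitted. For odd $k$, an even non-singular form over $\Z B(k)$ has a codimension two Arf invariant in $\Z/2$ \cite[\S6]{HKT}. The least rank for which it can be non-zero was left open in \cite[Remark 1.1]{HKT}.

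\begin{thmb}\leavevmode
\begin{enumerate}
\item[(i)] Let $\pi=\pi_1(X)$ be a nontrivial geometrically $2$-dimensional group, and let $r\ge2$. There are infinitely many homotopy types of topological $4$-manifolds which are stably homeomorphic to $M(X,0)\,\#\,r\,\CP^2$ and have the same Euler characteristic.
\item[(ii)] For every odd $k$, the least rank of a form over $\Z B(k)$ with non-zero Arf invariant is two. It is attained by a smooth spin manifold of signature zero.
\end{enumerate}
\end{thmb}

Theorem A follows from a general diagonalization theorem. For infinite $\pi$, the $L^2$-index theorem gives $\chi(M)-\sign(M)=2b^-_{(2)}(M)-2b_1^{(2)}(\pi)$, where $b^-_{(2)}(M)$ is the von Neumann dimension of the space of anti-self-dual $L^2$-harmonic forms on $\wM$ (see \cite{L2}).

\begin{definition}
A $4$-manifold $M$ is \emph{$L^2$-definite} if $\pi$ is infinite and
\[
\chi(M)-\sign(M)=-2b_1^{(2)}(\pi).
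\]
\end{definition}

\begin{definition}\label{def:adm}
A finitely presented group is \emph{admissible} if it is residually finite and has at least one of the following properties.
\begin{enumerate}
\item[(i)] It is geometrically $2$-dimensional.
\item[(ii)] It has no non-abelian free subgroup.
\item[(iii)] Some subgroup of finite index maps onto $\Z$ with finitely generated kernel.
\item[(iv)] It is virtually residually finite rationally solvable (RFRS).
\end{enumerate}
\end{definition}

Class (ii) contains the amenable groups, class (iii) the groups of $4$-dimensional mapping tori, and class (iv) the right-angled Artin groups and all virtually special groups. Both definitions are inherited by finite coverings. Let $\Z^\infty$ denote the direct sum of countably many copies of $\Z$, with the standard inner product.

\begin{thmc}
Let $M$ be a smooth $L^2$-definite $4$-manifold with admissible fundamental group. Then $\pi_2(M)^\dag$, with the pairing $x\cdot y$, embeds isometrically in $\Z^\infty$. If $H^3(\pi;\La)=0$, it has an orthonormal $\Z$-basis. If in addition $\pi$ is torsion-free, then $\pi_2(M)^\dag$ is a finitely generated free $\La$-module and $s_M^\dag$ is represented by the identity matrix.
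\end{thmc}

Freeness of the module is part of the conclusion. For geometrically $2$-dimensional groups, Theorem C makes the classification of \cite{HKT} explicit.

\begin{cord}
Let $\pi=\pi_1(X)$ be a nontrivial, residually finite, geometrically $2$-dimensional group with $b_2^{(2)}(\pi)=0$, satisfying \textup{(W-AA)}. Let $M$ be a smooth $4$-manifold with fundamental group $\pi$ and with $b^-(M)=b_2(\pi)$, the least possible value. Put $r=\sign(M)$. Then $M$ is topologically $s$-cobordant to $M(X,0)\,\#\,r\,\CP^2$ if $r>0$, and to a double $M(X,w)$ if $r=0$.
\end{cord}

The conditions (W-AA) follow from the Farrell-Jones conjectures \cite[Remark 1.3]{HKT}. So the corollary applies, for example, to the groups of all closed aspherical surfaces \cite{BL}. The condition $b_2^{(2)}(\pi)=0$ holds for every torsion-free one-relator group \cite{DL}.

Hambleton and Teichner \cite{HT} found a definite form of rank four over $\Z[\Z]$ which is not extended from $\Z$. Friedl, Hambleton, Melvin and Teichner \cite{FHMT} proved that it cannot be realized smoothly, found infinitely many such forms, and conjectured that smooth manifolds with $\pi=\Z$ always have extended forms. Kawauchi \cite{Ka} treated the definite case of that conjecture. We take from \cite{FHMT} the idea of applying Donaldson's theorem to finite coverings; Bohr \cite{Bo} had used coverings in a similar way with Furuta's theorem. As is pointed out in \cite[Remark 1.7]{FHMT}, this argument stops as soon as the group of the covering has second homology, because the covering is then indefinite. This happens for every finite covering when $\pi=\Z^2$.

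We get around the difficulty in two ways. One is to cut out a small number of surfaces and use the correction terms of Behrens and Golla \cite{BG}. The other is to twist the coefficients and use Nakamura's theorem \cite{N}, which extends work of Fr\o yshov \cite{Fr}. Those two authors applied twisted coefficients to particular connected sums, such as $(T^2\times S^2)\,\#\,V$ with $V$ simply connected. Here no splitting is assumed. For the manifolds with $\chi=0$ that appear in Theorem A, see Hillman \cite{Hi}.

\begin{remark}
We do not classify indefinite forms; for polycyclic groups there are cancellation results in a stable range \cite{CS}. We also do not know whether admissibility is needed in Theorem C, or whether the condition $b_2^{(2)}(\pi)=0$ is needed in Corollary D.
\end{remark}

Section \ref{sec:strategy} reduces Theorem C to a statement about finite coverings. That statement is proved for geometrically $2$-dimensional groups in Section \ref{sec:fibres}, and for the other admissible groups in Section \ref{sec:twisted}. Section \ref{sec:class} contains the proofs of Corollary D and Theorem A, and Section \ref{sec:examples} contains the examples for Theorem B.

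\section{The strategy: finite coverings and diagonal lattices}\label{sec:strategy}

For a subgroup $H\subseteq\pi$ of finite index, let $M_H$ be the corresponding covering. A character $\omega\colon H\to\{\pm1\}$ defines a local system $\Z^\omega$ on $M_H$. The images of $x,y\in\pi_2(M)$ in $H_2(M_H;\Z^\omega)$ have intersection number
\[
\langle x,y\rangle_{H,\omega}=\sum_{g\in H}\omega(g)\,(g^{-1}x\cdot y).
\]
All of the gauge theory goes into the following statement, in which $\omega$ may be trivial.

\begin{proposition}\label{prop:finite}
Let $M$ be as in Theorem C. Every subgroup of finite index in $\pi$ contains a subgroup $H$ of finite index for which there are a character $\omega\colon H\to\{\pm1\}$ and a homomorphism $j\colon\pi_2(M)\to\Z^N$, for some $N$, with
\[
j(x)\cdot j(y)=\langle x,y\rangle_{H,\omega}\qquad\text{for all }x,y\in\pi_2(M).
\]
\end{proposition}

We assume this for the rest of the section and pass to the limit.

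\begin{lemma}\label{lem:embed}
If $M$ is as in Theorem C, then $\pi_2(M)^\dag$ embeds isometrically in $\Z^\infty$.
\end{lemma}

\begin{proof}
List the elements of the countable group $\pi_2(M)$ as $x_1,x_2,\dots$, and fix $n$. Only finitely many $g\ne1$ satisfy $g^{-1}x_i\cdot x_l\ne0$ for some $i,l\le n$. By residual finiteness, some subgroup of finite index contains none of them. Applying Proposition \ref{prop:finite} to this subgroup, we obtain vectors $v_1,\dots,v_n\in\Z^\infty$ with $v_i\cdot v_l=x_i\cdot x_l$.

The vector $v_i$ has at most $x_i\cdot x_i$ non-zero coordinates. After permuting the coordinates, we may therefore assume that each $v_i$ is supported in the first $\sum_{l\le i}x_l\cdot x_l$ of them. The tuples $(v_1,\dots,v_n)$ with these properties form a finite non-empty set. As $n$ varies these sets form an inverse system, and its limit is non-empty. So there is a map $\pi_2(M)\to\Z^\infty$ which preserves products.

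Such a map is additive, since $\Z^\infty$ is positive definite. Its kernel consists of the classes orthogonal to all of $\pi_2(M)$, and this is the radical of $s_M$.
\end{proof}

The embedding need not be compatible with any action of $\pi$. Nevertheless, each coordinate defines a $\La$-linear functional.

\begin{lemma}\label{lem:basis}
Suppose that $P=\pi_2(M)^\dag$ is embedded isometrically in $\Z^\infty$, and that every $\La$-linear map $P\to\La$ has the form $s_M^\dag(-,y)$ with $y\in P$. Then $P$ is spanned by the standard basis vectors that it contains.
\end{lemma}

\begin{proof}
Let $e$ be a standard basis vector and let $0\neq x\in P$. We claim that $gx\cdot e\ne0$ for only finitely many $g\in\pi$. Each translate $gx$ is orthogonal to $hx$ for all but finitely many $h$. If the claim failed, we could therefore choose infinitely many pairwise orthogonal translates $g_ix$ with $g_ix\cdot e\ne0$. Bessel's inequality would give $\sum_i(g_ix\cdot e)^2\le x\cdot x$, which is impossible for an infinite sum of positive integers.

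It follows that $f(x)=\sum_g(g^{-1}x\cdot e)\,g$ defines a $\La$-linear map $P\to\La$. Write $f=s_M^\dag(-,y)$. Comparing coefficients of the identity gives $x\cdot e=x\cdot y$ for all $x\in P$. In particular $y\cdot y=y\cdot e$. The only integer vectors with this property are $y=0$ and $y=e$. Hence each standard basis vector is either orthogonal to $P$ or contained in $P$.
\end{proof}

\begin{proof}[The proof of Theorem C]
The first assertion is Lemma \ref{lem:embed}. The cokernel of the adjoint $\pi_2(M)\to\Hom_\La(\pi_2(M),\La)$ of $s_M$ is $H^3(\pi;\La)$, and its kernel is $H^2(\pi;\La)$ \cite[Corollary 3.2]{HKT}. If $H^3(\pi;\La)=0$, then Lemma \ref{lem:basis} applies and gives an orthonormal $\Z$-basis.

The vectors of square one are exactly the basis vectors and their negatives, so $\pi$ permutes the pairs $\{\pm e\}$. The stabilizer of such a pair is the support of $s_M^\dag(e,e)$, and hence is finite. If $\pi$ is torsion-free, the action is free. Representatives for the orbits then form a $\La$-basis in which $s_M^\dag$ is the identity matrix. This basis is finite, because the functional taking the value $1$ on each of its members is given by pairing with an element of $\pi_2(M)^\dag$.
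\end{proof}

\section{Fibres and correction terms}\label{sec:fibres}

In this section $\pi$ is a nontrivial geometrically $2$-dimensional group, $X$ is a finite aspherical $2$-complex with fundamental group $\pi$, and $c\colon M\to X$ is the classifying map. We identify $H_2(M;\Z)$ with $H^2(M;\Z)$ and work modulo torsion.

\begin{lemma}\label{lem:numerics}
We have $b^-(M)\ge b_2(\pi)$. The manifold $M$ is $L^2$-definite if and only if $b^-(M)=b_2(\pi)$ and $b_2^{(2)}(\pi)=0$.
\end{lemma}

\begin{proof}
Since $c$ is $2$-connected, it is injective on $H^2(X;\Q)$. The image is totally isotropic because $H^4(X;\Q)=0$. This gives the inequality. Next,
\begin{equation}\label{eq:chi}
\chi(M)-\sign(M)=2\bigl(1-b_1(\pi)+b^-(M)\bigr),
\end{equation}
and $\chi(X)=1-b_1(\pi)+b_2(\pi)=b_2^{(2)}(\pi)-b_1^{(2)}(\pi)$. Therefore
\[
\chi(M)-\sign(M)+2b_1^{(2)}(\pi)=2\bigl(b^-(M)-b_2(\pi)\bigr)+2b_2^{(2)}(\pi),
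\]
and both terms on the right are non-negative.
\end{proof}

Suppose that $M$ is $L^2$-definite. Let $I(M)$ be the smallest direct summand of $H^2(M;\Z)/\mathrm{torsion}$ containing the image of $c^*$. It is totally isotropic of rank $b^-(M)$. Hence
\[
L(M)=I(M)^\perp/I(M)
\]
is a positive definite unimodular lattice of rank $\sign(M)$. We will show that it is diagonal. Two published results are needed.

\begin{theorem}[Elkies \cite{E}]\label{thm:elkies}
A positive definite unimodular lattice $L$ is diagonal if every characteristic vector $w$ satisfies $w\cdot w\ge\rank L$.
\end{theorem}

\begin{theorem}[Behrens and Golla \cite{BG}]\label{thm:BG}
There is a rational number $D(Y,\ft)$, defined for each closed connected oriented $3$-manifold $Y$ with a torsion $\mathrm{spin}^c$ structure $\ft$, which is additive under connected sums and has the following property. If $(W,\fs)$ is a compact smooth $\mathrm{spin}^c$ $4$-manifold with boundary $(Y,\ft)$ and positive semidefinite intersection form, then
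\[
b^+(W)-c_1(\fs)^2\le D(Y,\ft).
\]
\end{theorem}

This is the main inequality of \cite{BG} with the orientation reversed, together with the additivity of their twisted correction term $\underline d$. Explicitly, $D(Y,\ft)=4\underline d(-Y,\ft)+2b_1(Y)$.

\begin{proposition}\label{prop:L}
If $M$ is smooth and $L^2$-definite, and $\pi$ is residually finite, then $L(M)$ is diagonal.
\end{proposition}

\begin{proof}
Write $I=I(M)$ and $L=L(M)$, and let $w\in L$ be characteristic. The intersection lattice of $M$ splits as $U\perp L$, where $U$ is unimodular and contains $I$ as a Lagrangian. The linear function $x\mapsto x\cdot x\pmod 2$ on $U$ vanishes on $I$. Since $U/I$ is dual to $I$, this function is given by pairing with some $u\in I$. Then $u+w$ is characteristic, so modulo torsion it is the first Chern class of a $\mathrm{spin}^c$ structure $\fs$ on $M$. We have
\[
c_1(\fs)^2=w\cdot w\qquad\text{and}\qquad c_1(\fs)\in I^\perp .
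\]

Mark a point in the interior of each $2$-cell of $X$, and make $c$ transverse to these points. We call the components of their preimages the \emph{fibres}. They are finitely many disjoint closed oriented surfaces with trivial normal bundles. Each fibre $F$ is mapped to a point, so its class lies in $I^\perp$. It has square zero and $L$ is definite, so its class lies in $I$. In particular $c_1(\fs)$ vanishes on a tubular neighbourhood $F\times D^2$. Choose $C\ge0$ such that
\[
D\bigl(\partial(F\times D^2),\fs\bigr)\le C\qquad\text{for every fibre }F.
\]

Now let $M'\to M$ be a connected covering of finite degree $d$, let $X'\to X$ be the corresponding covering, and let $\fs'$ be the pullback of $\fs$. The manifold $M'$ is again $L^2$-definite. Each fibre has $d$ disjoint lifts to $M'$, and these are the fibres of $M'\to X'$. As above, their classes lie in $I(M')$. They span it rationally, since $H^2(X';\Q)$ is generated by the classes dual to the $2$-cells. So we can choose
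\[
m=b_2(X')
\]
lifts $F_1,\dots,F_m$ whose classes form a basis of $I(M')\otimes\Q$.

Join their tubular neighbourhoods by $1$-handles to obtain a boundary connected sum $V\subset M'$ of the manifolds $F_i\times D^2$. If $m=0$, take $V$ to be a ball. Let $W$ be the closure of $M'\setminus V$. Every class in $H_2(W)$ is orthogonal to the $F_i$, and hence to $I(M')$. Thus $W$ is positive semidefinite. The intersection form of $V$ is zero, so Novikov additivity gives
\[
b^+(W)=\sign(W)=\sign(M')=d\rank L .
\]
The class $c_1(\fs')$ vanishes on $V$. Therefore $\fs'$ is torsion on $\partial W$, and
\[
c_1(\fs'|_W)^2=c_1(\fs')^2=d\,(w\cdot w).
\]
The boundary of $W$ is the connected sum of the manifolds $-\partial(F_i\times D^2)$. Each $F_i\times D^2$ has a unique $\mathrm{spin}^c$ structure with $c_1=0$ and admits an orientation-reversing diffeomorphism. So each summand contributes at most $C$ to $D(\partial W,\fs')$, and Theorem \ref{thm:BG} gives
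\begin{equation}\label{eq:defect}
\rank L-w\cdot w\le C\,\frac{b_2(X')}{d}.
\end{equation}

The constant $C$ does not depend on the covering. Let $X'$ run through the coverings given by a descending chain of normal subgroups of finite index with trivial intersection. By L\"uck's approximation theorem \cite{L1}, the ratios $b_2(X')/d$ converge to $b_2^{(2)}(\pi)$, which is zero by Lemma \ref{lem:numerics}. Hence $w\cdot w\ge\rank L$, and Theorem \ref{thm:elkies} applies.
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:finite} in case \textup{(i)}]
Let $H$ be any subgroup of finite index and let $\omega$ be trivial. Spherical classes in $M_H$ map to zero in the homology of the aspherical complex, so they lie in $I(M_H)^\perp$. The composite
\[
\pi_2(M)\to I(M_H)^\perp\to L(M_H)
\]
takes $\langle x,y\rangle_{H,\omega}$ to the product in $L(M_H)$. This lattice is diagonal by Proposition \ref{prop:L}, applied to $M_H$.
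\end{proof}

\section{Twisted intersection forms}\label{sec:twisted}

For the remaining admissible groups we choose $\omega$ so that the twisted intersection form is definite. We use the following special case of \cite[Theorem 1.1]{N}.

\begin{theorem}[Nakamura]\label{thm:N}
Let $Z$ be a smooth $4$-manifold and let $\omega\in H^1(Z;\Z/2)$ be a non-zero class with $\omega^2=0$. If the intersection form on $H_2(Z;\Z^\omega)/\mathrm{torsion}$ is definite, then it is diagonal.
\end{theorem}

An epimorphism $\phi\colon G\to\Z=\langle t\rangle$ makes $\Q[t^{\pm1}]$ and $\Q(t)$ into $G$-modules. Put
\[
b_1(G,\phi)=\dim_{\Q(t)}H_1(G;\Q(t)).
\]
This is the rank of the $\Q[t^{\pm1}]$-module $H_1(\ker\phi;\Q)$.

\begin{lemma}\label{lem:alexander}
Let $M$ be $L^2$-definite, and suppose that $\pi$ has one of the properties \textup{(ii)--(iv)} of Definition \ref{def:adm}. Then every subgroup $\pi'$ of finite index contains a subgroup $G$ of finite index with an epimorphism $\phi\colon G\to\Z$ such that
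\[
b_1(G,\phi)\le b_1^{(2)}(G).
\]
\end{lemma}

\begin{proof}
In case (ii) take $G=\pi'$. Formula \eqref{eq:chi}, which holds for any fundamental group, shows that $b_1(G)\ge1$ because $M_G$ is $L^2$-definite. Choose an epimorphism $\phi$. By Bieri and Strebel \cite[Theorem A]{BS}, it is the projection of an HNN extension with finitely generated base group. The extension is ascending, since $G$ has no non-abelian free subgroup. So $\ker\phi$ is an ascending union of copies of one finitely generated group, and $H_1(\ker\phi;\Q)$ is finite-dimensional. Thus $b_1(G,\phi)=0$.

In case (iii), intersect $\pi'$ with the given subgroup. The intersection again maps onto an infinite cyclic group with finitely generated kernel, and so $b_1(G,\phi)=0$.

In case (iv) we may assume that $\pi'$ is RFRS. Its group algebra $\Q\pi'$ then embeds in the Linnell division ring $\mathcal D$, over which the $L^2$-Betti numbers are computed. We use the following result of Kielak, which is \cite[Theorem 5.2]{Ki} for a chain complex with two terms. If a square matrix $A$ over $\Q\pi'$ is invertible over $\mathcal D$, then there are a subgroup $G$ of finite index and an epimorphism $\phi\colon G\to\Z$ such that $A$, regarded as a matrix over $\Q G$, is invertible over the Novikov ring of $(G,\phi)$.

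Take a finite presentation of $\pi'$ with $n$ generators. Its Fox matrix has rank $\rho=n-1-b_1^{(2)}(\pi')$ over $\mathcal D$. Apply Kielak's theorem to an invertible $\rho\times\rho$ submatrix, and let $d=[\pi':G]$. The Novikov ring maps to $\Q((t))$ by means of $\phi$. So, in the chain complex of the corresponding covering with coefficients in $\Q(t)$, the second differential has rank at least $d\rho$. The first has rank $d$, since $H_0(G;\Q(t))=0$. Hence
\[
b_1(G,\phi)\le d(n-1-\rho)=d\,b_1^{(2)}(\pi')=b_1^{(2)}(G).\qedhere
\]
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:finite} in cases \textup{(ii)--(iv)}]
Choose $(G,\phi)$ as in Lemma \ref{lem:alexander}. When $n$ is a power of $2$, the polynomial $t^n+1$ is irreducible over $\Q$. Choose such an $n$ for which $t^n+1$ does not divide the order of the torsion submodule of $H_1(G;\Q[t^{\pm1}])$. Put
\[
H=\phi^{-1}(n\Z),\qquad \omega(g)=(-1)^{\phi(g)/n},\qquad Z=M_H .
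\]
As a class in $H^1(Z;\Z/2)$, the character $\omega$ is non-zero. It is the reduction of an integral class, so its square vanishes.

Write $b_i^\omega$ for the Betti numbers of $Z$ with coefficients in $\Z^\omega$. By Shapiro's lemma and the universal coefficient theorem over $\Q[t^{\pm1}]$,
\[
b_1^\omega=\dim_\Q H_1\bigl(G;\Q[t^{\pm1}]/(t^n+1)\bigr)=n\,b_1(G,\phi)\le b_1^{(2)}(H).
\]
We also have $b_0^\omega=b_4^\omega=0$ and $b_3^\omega=b_1^\omega$. Since $Z$ is $L^2$-definite,
\[
b_2^\omega=\chi(Z)+2b_1^\omega\le\chi(Z)+2b_1^{(2)}(H)=\sign(Z).
\]

The rational intersection form of the double covering of $Z$ defined by $\omega$ is, up to a positive scalar, the sum of the untwisted and twisted forms of $Z$. That covering has signature $2\sign(Z)$, so the twisted form has signature $\sign(Z)$. Its rank is at most its signature, and therefore it is positive definite. By Theorem \ref{thm:N} it is diagonal. We take for $j$ the natural map $\pi_2(M)\to H_2(Z;\Z^\omega)/\mathrm{torsion}$.
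\end{proof}

This completes the proof of Theorem C.

\section{Classification}\label{sec:class}

We recall the facts from \cite{HKT} that we need for a geometrically $2$-dimensional group $\pi=\pi_1(X)$. The module $\pi_2(M)^\dag$ is finitely generated and stably free, and $s_M^\dag$ is non-singular. The signature of $s_M^\dag\otimes_\La\Z$ is $\sign(M)$, and comparison with a stabilized double gives
\begin{equation}\label{eq:rank}
\rank\pi_2(M)^\dag=\chi(M)-2\chi(X)
\end{equation}
(see \cite[\S4]{HKT}). If $s_M$ is even, then $w_2(M)$ is pulled back from a unique class $w\in H^2(\pi;\Z/2)$, its \emph{$w_2$-type}. All manifolds with odd forms are assigned one further $w_2$-type. Under the conditions (W-AA), two manifolds with the same Kirby-Siebenmann invariant are $s$-cobordant if there is an isometry of their reduced forms preserving $w_2$-types \cite[Theorem C and Remark 1.4]{HKT}.

\begin{proof}[The proof of Corollary D]
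By Lemma \ref{lem:numerics}, $M$ is $L^2$-definite. The group $\pi$ is torsion-free and $H^3(\pi;\La)=0$. By Theorem C, the form $s_M^\dag$ is an identity matrix, whose size must be $r=\sign(M)$.

If $r>0$, then $M$ and $M(X,0)\,\#\,r\,\CP^2$ have the same odd reduced form. If $r=0$, then $s_M=0$, and $M$ has the same reduced form and $w_2$-type as some $M(X,w)$. All of these manifolds are smooth, so their Kirby-Siebenmann invariants vanish. The theorem just quoted gives the $s$-cobordism.
\end{proof}

For groups which are highly connected at infinity, Theorem C also restricts the group.

\begin{proposition}\label{prop:asph}
Let $M$ be as in Theorem C. Suppose that $\pi$ is torsion-free and that $H^i(\pi;\La)=0$ for $i\le3$. Then $s_M$ is an identity matrix, $\pi$ has cohomological dimension $4$, and the classifying map induces an isomorphism $H_4(M;\Z)\cong H_4(\pi;\Z)$.
\end{proposition}

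\begin{proof}
The radical $H^2(\pi;\La)$ vanishes, so Theorem C shows that $\pi_2(M)$ is free with an orthonormal basis. Attach $3$-cells to $M$ along this basis to obtain a space $K$. Its universal covering satisfies
\[
H_2(\widetilde K)=0,\qquad H_3(\widetilde K)\cong H_3(\wM)\cong H^1(\pi;\La)=0,\qquad H_4(\widetilde K)\cong H_4(\wM)=0 .
\]
So $K$ is aspherical and has the homotopy type of a $4$-complex. Attaching $3$-cells does not change $H_4$.
\end{proof}

\begin{proof}[The proof of Theorem A]
The group $\pi$ is amenable and residually finite. It is infinite, since \eqref{eq:chi} gives $b_1(\pi)\ge1$. So $b_1^{(2)}(\pi)=0$ \cite{L2}, and $M$ is $L^2$-definite.

The groups $B(k)$ satisfy (W-AA) \cite[\S6]{HKT}, and Freedman's $s$-cobordism theorem holds for them \cite{FQ}. In this case the result follows from Lemma \ref{lem:numerics} and Corollary D.

Now let $\pi$ be torsion-free and virtually polycyclic, of Hirsch length $h$. It is a Poincar\'e duality group of dimension $h$. If $h\le2$, it is one of $B(0)$, $B(1)$ and $B(-1)$.

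Suppose that $h=3$. After passing to a finite covering, $\pi$ is orientable, so that $b_2(\pi)=b_1(\pi)$. The subspace $H^2(\pi;\Q)\subseteq H^2(M;\Q)$ is totally isotropic, and hence $b^-(M)\ge b_1(\pi)$. By \eqref{eq:chi}, this contradicts $\chi(M)=\sign(M)$.

If $h\ge4$, then Proposition \ref{prop:asph} applies and gives $h=4$. The group $\pi$ is the fundamental group of a smooth infra-solvmanifold $M_0$ \cite{Ba}. By the same proposition, $M_0$ can be oriented so that the classifying map $M\to M_0$ has degree one, and $s_M$ is the identity matrix of some size $r'$.

Kasprowski and Land \cite{KL} proved the following for a group which satisfies the Farrell-Jones conjectures and whose classifying space is a $4$-dimensional Poincar\'e complex: two $4$-manifolds with classifying maps of degree one are $s$-cobordant if they have isometric equivariant intersection forms and equal Kirby-Siebenmann invariants. The conjectures hold for $\pi$ by \cite{BFL}. So $M$ is $s$-cobordant, and hence homeomorphic, to $M_0\,\#\,r'\,\CP^2$. Finally $r'=\chi(M)=r$, since $\chi(M_0)=0$.
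\end{proof}

\section{Non-standard forms and Baumslag-Solitar groups}\label{sec:examples}

We begin with definite forms of rank two over $\Z[t^{\pm1}]$. Let $q$ be a power of $5$ with $q\geq125$, and put $s=(t-t^{-1})^{q-2}$. Then $\bar s=-s$, and
\[
A_q=\begin{pmatrix}2-s^2&7+5s\\ 7-5s&25\end{pmatrix}
\]
is a hermitian matrix of determinant $1$. Setting $t=1$ gives an odd positive definite integral form. For a hermitian form over a group ring, we continue to write $x\cdot x$ for the identity coefficient of its value on $(x,x)$.

\begin{lemma}\label{lem:long}
For the form $A_q$ we have $x\cdot x>0$ whenever $x\ne0$. Every set which generates the underlying abelian group contains an element with $x\cdot x\ge q/50$.
\end{lemma}

\begin{proof}
Let $x=(\xi,\eta)$ and put $\zeta=(7+5s)\xi+25\eta$. A direct expansion gives $25\,xA_q\bar x^{T}=\xi\bar\xi+\zeta\bar\zeta$. So $25\,(x\cdot x)$ is the sum of the squares of the coefficients of $\xi$ and $\zeta$, which proves positivity. Since $\zeta-7\xi=5(s\xi+5\eta)$, the polynomial $s\xi$ has at most $25\,(x\cdot x)$ coefficients which are non-zero modulo $5$.

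A generating set contains an element with $\xi(1)\not\equiv0\pmod5$. In the ring
\[
\mathbb F_5[t]/(t^q-1)=\mathbb F_5[t]/(t-1)^q,
\]
the element $(t-1)s\xi$ is then a non-zero scalar multiple of $(t-1)^{q-1}=1+t+\dots+t^{q-1}$. Therefore $s\xi$ has at least $q/2$ non-zero coefficients modulo $5$.
\end{proof}

\begin{proof}[The proof of Theorem B\textup{(i)}]
By \cite[Theorem 10.7A]{FQ}, the odd form $A_q\perp\langle1\rangle^{r-2}$ is realized by a topological $4$-manifold $N_q$ with fundamental group $\Z$ and trivial Kirby-Siebenmann invariant. We transfer it to $\pi$ in the manner of \cite[Theorem 1.6]{FHMT}. Choose $1\ne g\in\pi$. Remove a copy of $S^1\times D^3$ representing $g$ from $M(X,0)$, and one representing $t$ from $N_q$, and glue the complements. The resulting manifold $M_q$ has fundamental group $\pi$, signature $r$, Euler characteristic $2\chi(X)+r$ and trivial Kirby-Siebenmann invariant.

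A basis of $\pi_2(N_q)$ can be represented away from the deleted circle. So $s_{M_q}^\dag$ contains the non-singular form obtained from $A_q\perp\langle1\rangle^{r-2}$ by substituting $g$ for $t$. By \eqref{eq:rank}, its orthogonal complement is stably free of rank zero. It therefore vanishes, by Kaplansky's theorem that matrix rings over $\Z\pi$ are directly finite. In particular $s_{M_q}$ is odd, and $M_q$ is stably homeomorphic to $M(X,0)\,\#\,r\,\CP^2$ by \cite[Lemma 4.1]{HKT}.

Let $\mu(M)$ be the least number $\mu$ such that the classes with $|x\cdot x|\le\mu$ generate the abelian group $\pi_2(M)^\dag$. It is a homotopy invariant, and it is finite because $\pi_2(M)^\dag$ is a finitely generated $\La$-module. The lattice $\pi_2(M_q)^\dag$ is positive definite and has the lattice of $A_q$ as an orthogonal summand. Projecting to this summand and applying Lemma \ref{lem:long}, we find that $\mu(M_q)\ge q/50$. So the manifolds $M_q$ represent infinitely many homotopy types.
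\end{proof}

\begin{remark}
The identity matrix has $\mu=1$. If $\pi$ is residually finite and $b_2^{(2)}(\pi)=0$, then Theorem C shows that no $M_q$ is homotopy equivalent to a smooth manifold.
\end{remark}

Finally, let $\pi=B(k)$ with $k=2m+1$, and let $X$ be the complex of the standard presentation. Recall from \cite[\S6]{HKT} that $L_4(\Z\pi)\cong\Z\oplus\Z/2$, detected by the signature and the Arf invariant.

\begin{proof}[The proof of Theorem B\textup{(ii)}]
An even non-singular form has even rank, as one sees by applying the augmentation, and a stably free module of rank zero vanishes. So the least rank is at least two.

Let $\Sigma$ be the closed non-orientable surface with
\[
\pi_1(\Sigma)=\langle a,b,c\mid aba^{-1}b^{-1}c^{-2}\rangle .
\]
Here $a$ and $b$ preserve orientation and $c$ reverses it. Sending $c$ to $b^m$ takes the relator to that of $B(k)$. We obtain a map $\Sigma\to X$ for which the centre of the $2$-cell has a single transverse preimage. The kernel of the induced map on fundamental groups is normally generated by $\gamma=cb^{-m}$.

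Let $p\colon N\to\Sigma$ be the linear torus bundle with monodromy
\[
a\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
b\mapsto\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
c\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Then $\pi_1(N)=\Z^2\rtimes\pi_1(\Sigma)$. The normal closure of $\gamma$ in this group contains $e_1-e_2\in\Z^2$, and also its image $-e_2$ under $a$. So it contains $\Z^2$, and the quotient is $B(k)$.

The tangent bundle of $N$ is $p^*(T\Sigma\oplus E)$, where $E$ is the flat plane bundle with the same monodromy. Deforming the first matrix to the identity shows that $E$ is the sum of a trivial line bundle and the orientation line bundle of $\Sigma$. Since $w_2(\Sigma)=w_1(\Sigma)^2$, the bundle $T\Sigma\oplus E$ is spin. Give $N$ the pulled back spin structure. It restricts on each torus fibre to the translation-invariant structure, which does not bound. Also $\chi(N)=0$, and $\sign(N)=0$ because $p_1(N)=0$.

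Let $M$ be obtained by spin surgery on a circle representing $\gamma$. It is a smooth spin manifold with fundamental group $B(k)$, signature zero and $\chi(M)=2$. By \eqref{eq:rank}, its reduced form has rank two. The manifolds $M$ and $N$ are spin bordant over $X$. Taking the preimage of the centre of the $2$-cell defines a homomorphism
\[
\Omega_4^{TopSpin}(X)\to\Omega_2^{TopSpin}=\Z/2 .
\]
It sends $[N]$ to the class of the torus fibre, which is non-zero. Hence $[M]\ne0$.

Suppose that $\Arf(M)=0$. Then $s_M^\dag$ is stably hyperbolic. By \cite[Theorem A]{HKT}, $M$ is stably homeomorphic over $X$ to $M(X,0)$. But every spin structure on $M(X,0)$ extends over the $5$-dimensional thickening of $X$, and the same is true after adding copies of $S^2\times D^3$. This would give $[M]=0$. Therefore $\Arf(M)=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFL} A.~Bartels, F.~T. Farrell and W.~L\"uck, \emph{The Farrell-Jones conjecture for cocompact lattices in virtually connected Lie groups}, J. Amer. Math. Soc. \textbf{27} (2014), 339--388.

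\bibitem{BL} A.~Bartels and W.~L\"uck, \emph{The Borel conjecture for hyperbolic and CAT(0)-groups}, Ann. of Math. (2) \textbf{175} (2012), 631--689.

\bibitem{Ba} O.~Baues, \emph{Infra-solvmanifolds and rigidity of subgroups in solvable linear algebraic groups}, Topology \textbf{43} (2004), 903--924.

\bibitem{BG} S.~Behrens and M.~Golla, \emph{Heegaard Floer correction terms, with a twist}, Quantum Topol. \textbf{9} (2018), 1--37.

\bibitem{BS} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

\bibitem{Bo} C.~Bohr, \emph{On the signatures of even $4$-manifolds}, Math. Proc. Cambridge Philos. Soc. \textbf{132} (2002), 453--469.

\bibitem{CS} D.~Crowley and J.~Sixt, \emph{Stably diffeomorphic manifolds and $l_{2q+1}(\Z[\pi])$}, Forum Math. \textbf{23} (2011), 483--538.

\bibitem{DL} W.~Dicks and P.~A. Linnell, \emph{$L^2$-Betti numbers of one-relator groups}, Math. Ann. \textbf{337} (2007), 855--874.

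\bibitem{D} S.~K. Donaldson, \emph{The orientation of Yang-Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. \textbf{26} (1987), 397--428.

\bibitem{E} N.~D. Elkies, \emph{A characterization of the $\Z^n$ lattice}, Math. Res. Lett. \textbf{2} (1995), 321--326.

\bibitem{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem{FHMT} S.~Friedl, I.~Hambleton, P.~Melvin and P.~Teichner, \emph{Non-smoothable four-manifolds with infinite cyclic fundamental group}, Int. Math. Res. Not. (2007), Art. ID rnm031.

\bibitem{Fr} K.~A. Fr\o yshov, \emph{$4$-manifolds and intersection forms with local coefficients}, J. Differential Geom. \textbf{91} (2012), 233--259.

\bibitem{HKT} I.~Hambleton, M.~Kreck and P.~Teichner, \emph{Topological $4$-manifolds with geometrically two-dimensional fundamental groups}, J. Topol. Anal. \textbf{1} (2009), 123--151.

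\bibitem{HT} I.~Hambleton and P.~Teichner, \emph{A non-extended hermitian form over $\Z[\Z]$}, Manuscripta Math. \textbf{93} (1997), 435--442.

\bibitem{Hi} J.~A. Hillman, \emph{Four-manifolds, geometries and knots}, Geom. Topol. Monogr., vol.~5, 2002.

\bibitem{KL} D.~Kasprowski and M.~Land, \emph{Topological $4$-manifolds with $4$-dimensional fundamental group}, Glasg. Math. J. \textbf{64} (2022), 454--461.

\bibitem{Ka} A.~Kawauchi, \emph{Splitting a $4$-manifold with infinite cyclic fundamental group, revised in a definite case}, J. Knot Theory Ramifications \textbf{23} (2014), 1450029.

\bibitem{Ki} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem{L1} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{L2} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

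\bibitem{N} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole equations and intersection forms with local coefficients of four-manifolds}, Math. Ann. \textbf{357} (2013), 915--939.

\end{thebibliography}
\end{document}
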